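# Approximate Sequence-to-Graph Alignment in Strongly Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Deciding whether a string occurs in a labeled graph takes quadratic time under the Orthogonal Vectors Hypothesis (OVH), even on elastic founder graphs and even after polynomial-time indexing (Equi et al., ISAAC 2021). The known ways around this barrier restrict the graph. We leave the graph unrestricted and allow a small fraction of errors.

For every fixed $\varepsilon>0$, we estimate the edit distance between a string $Q$ and an **arbitrary labeled graph** within $\varepsilon|Q|$ in randomized time $O(n^{2-\delta})$. Here $n$ is the input size and $\delta=\delta(\varepsilon)>0$. On acyclic graphs we also output the alignment. The main tool estimates the optimal path value in a layered graph of polynomial width while reading a polynomially small fraction of its layers.

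## 1 Introduction

Aligning a sequence to a graph is a basic operation of computational pangenomics. Given a labeled graph $G$ of size $N$ and a string $Q$ of length $m$, one asks for the smallest edit distance $\mathrm{ed}(Q,G)$ between $Q$ and the label of a walk. Dynamic programming solves this in $O(Nm)$ time [15, 16].

Under OVH, even deciding whether $\mathrm{ed}(Q,G)=0$ requires essentially this much time [6], and polynomial-time indexing does not help [7]. Equi, Norri, Alanko, Cazaux, Tomescu and Mäkinen [8] proved both statements for *elastic founder graphs* (EFGs), which are induced by multiple sequence alignments. Quadratic hardness of matching in graphs also follows from hardness of formula satisfiability [12].

Subquadratic algorithms have therefore been sought for special classes. These include repeat-free and semi-repeat-free EFGs [8], Wheeler graphs [11], and generalized degenerate strings [10].

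We ask whether the barrier survives approximation. A multiplicative approximation would distinguish distance zero from positive distance, so some additive error is unavoidable under OVH. We show that any constant fraction of $m$ suffices. Throughout, $n=N+m$, and the algorithms succeed with high probability.

**Theorem 1.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for any labeled graph $G$ and string $Q$, one can estimate $\mathrm{ed}(Q,G)$ within $\varepsilon m$ in randomized time $O(n^{2-\delta})$.*

**Theorem 2.** *If $G$ is acyclic, one can also output a path and an alignment of cost at most $\mathrm{ed}(Q,G)+\varepsilon m$. In this case $\delta=\mathrm{poly}(\varepsilon)$.*

There is no assumption on the alphabet, degrees, width or repeats. To our knowledge, no strongly subquadratic algorithm was known even for distinguishing an exact occurrence from distance $\varepsilon m$ in an acyclic graph.

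For two strings, more is known. Andoni, Krauthgamer and Onak [1] approximate edit distance by hierarchical sampling. Mao and Rubinstein [14] give approximation schemes in time $n^2/2^{\log^{\Omega(1)}n}$ by sampling columns of the alignment grid. A recent preprint [18] gives an almost-linear scheme for edit distance. We do not improve these results. A graph adds a difficulty absent from the grid: a walk can remember $\Theta(\log n)$ bits and use them to do well exactly on the sampled positions.

Our sampling theorem (Theorem 3) handles such memory. It starts from a constant-size estimator that gains slightly over ignoring unread information. It then composes this estimator across scales, using the fact that the memory of a walk is shared among all scales.

Several ingredients come from elsewhere. Hierarchical sampling is from [1, 14]. To our recollection, [18] also refines tables in rounds with an online predictor. We use multiplicative weights [5, 9], random-priority representatives as in min-wise hashing [4], and directed low-diameter decompositions [2].

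Section 2 gives definitions and states the sampling theorem. Section 3 treats acyclic graphs, and Section 4 treats general graphs. Section 5 proves the sampling theorem. Section 6 discusses what remains open.

## 2 Definitions and basic tools

Logarithms are binary, $(x)_+=\max(x,0)$, and $\tilde O$ hides polylogarithmic factors. We fix $\varepsilon\le1/2$ and take inputs to be sufficiently large. It suffices to prove error bounds $O(\varepsilon m)$ with an absolute constant.

### 2.1 Labeled graphs and alignments

A *labeled graph* is a directed multigraph $G=(V,E)$ with a character on each edge, and $N=|V|+|E|$. Graphs with strings on nodes, such as EFGs, convert to this form with linear overhead. Walks may be empty. We write $d(x,y)$ for unweighted distance.

Add isolated nodes so that $|V|=\Theta(N)$. Then add a source $s$ with an edge to every node, labeled by a new character. Requiring walks to start at $s$ changes the answer by at most one, which we ignore. The *size* of a node is one plus its in-degree, and the size of a node set is the sum of these.

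The *alignment graph* has nodes $(v,j)$ for $0\le j\le m$, and the following edges:

- $(v,j)\to(v,j+1)$, of cost 1;
- $(u,j)\to(v,j)$, of cost 1, for each edge $(u,v)$;
- $(u,j)\to(v,j+1)$ for each edge $(u,v)$, of cost 0 if its label is $Q[j+1]$ and 1 otherwise.

Its distances satisfy
$$d(x,y)-\tau\ \le\ \mathrm{dist}\big((x,j),(y,j+\tau)\big)\ \le\ d(x,y)+\tau. \tag{1}$$

For the analysis, fix a cheapest path from $(s,0)$ to position $m$. Its cost is at most $m$, so its walk in $G$ has at most $2m$ edges. Let $(p_j,j)$ be its first node at position $j$. For $I=[j,j']$, let $W(I)$ be the subwalk from $p_j$ to $p_{j'}$, and let $\mathrm{cost}(I)$ be the cost of this part. The subwalk has at most $\mathrm{cost}(I)+|I|$ edges.

### 2.2 Layered graphs

A *layered graph* of length $L$ has vertex sets $U_0,\dots,U_L$. Its *layer* $t$ is a set of edges from $U_{t-1}$ to $U_t$. Its *width* is $\max_t|U_t|$. A path $P$ visits one vertex $P_t$ of each set. For edge weights $w$, let $\mathrm{opt}(w)$ be the maximum path weight. An empty maximum is $-\infty$.

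**Theorem 3 (sampling).** *Fix $\varepsilon$ and $C\ge1$. There is $\delta(\varepsilon,C)=\mathrm{poly}(\varepsilon/C)\in(0,1)$ with the following property. Given only $L$, one can draw a set $R$ of at most $L^{1-\delta(\varepsilon,C)}$ layers. Consider any layered graph of length $L$ and width at most $L^C$, with weights $w^0\le w\le w^0+1$. Given the graph, all of $w^0$, and $w$ on $R$, one can estimate $\mathrm{opt}(w)$ within $\varepsilon L$ in polynomial time, with failure probability $L^{-\omega(1)}$.*

By negating and scaling, the theorem also applies to minimum costs. If each edge cost is known to lie in an interval of length $\Delta$, the error is $\varepsilon\Delta L$. We can fix the endpoints by making $U_0$ and $U_L$ singletons. One set $R$ serves polynomially many instances.

### 2.3 Basic tools

Besides standard tail bounds, the proofs of Theorems 1–3 use one external result.

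**Lemma 1 (Bernstein, Nanongkai and Wulff-Nilsen [2]).** *Given an unweighted digraph and a positive integer $D$, one can remove a random edge set in near-linear time such that:*

- *any two nodes in the same remaining strongly connected component are at distance at most $D$, in both directions, in the input graph;*
- *each edge is removed with probability $O(\log^2|V|/D+|V|^{-10})$.*

We call these components *clusters*. We always apply the lemma on the full node set, so the last term is negligible.

## 3 Alignment to acyclic graphs

The acyclic case shows how sampling saves time.

**Proof of Theorem 2.** Let $M=\lfloor n^\xi\rfloor$. Choose $\xi=\mathrm{poly}(\varepsilon)$ small enough that all $M^{O(1)}$ terms below are at most $\sqrt n$. This is possible because the polynomial in Theorem 3 has degree $\mathrm{poly}(C/\varepsilon)$.

If $m\le n/M$, use dynamic programming. Otherwise, cut $Q$ into $L=M^2$ pieces of length $\tau=\lfloor m/L\rfloor$, deleting the $o(m)$ leftover characters.

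*Portals.* Make $s$ a portal, and make every other node a portal independently with probability $\Theta(\log n/(\varepsilon\tau))$. With high probability there are $\tilde O(n/\tau)\le M^4$ portals, and any $\varepsilon\tau$ consecutive nodes of the optimal path contain one. Moving each $p_{i\tau}$ back to the last portal adds at most $2\varepsilon\tau$ edits per piece.

*Layers.* Fix a topological order. A pair $(x,y)$ is *near* if the nodes after $x$, up to and including $y$, have total size at most $N/(\varepsilon L)$. Layer $i$ has an edge for each portal pair with $d(x,y)<\infty$. Its cost is the exact cost of aligning piece $i$ from $x$ to $y$ if the pair is near, and $d(x,y)+\tau$ otherwise.

Along a path, at most $\varepsilon L$ pairs are not near. By (1), each of them loses at most $2\tau$. The layered optimum is therefore at most $\mathrm{ed}(Q,G)+O(\varepsilon m)$, and every layered path can be realized at no greater cost.

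Breadth-first searches from the portals determine every cost within $2\tau$. Computing one layer exactly takes time
$$\tilde O\!\left(\frac n\tau\cdot\frac NL\cdot\tau\right)+M^{O(1)}=\tilde O(n^2/L).$$

*Sampling.* Split the layers into $M$ groups of $M$. Apply Theorem 3 to each group and each pair of endpoints, with one set $R$ per group. This takes $\tilde O(n^2/M^{\delta(\varepsilon,4)})$ time.

Choose the sequence of group endpoints with the least estimated total. Its true cost is at most $\mathrm{ed}(Q,G)+O(\varepsilon m)$. Finally, align each group exactly between its chosen endpoints. The topological intervals involved share only endpoints, so this takes $O(n^2/M)$ time. ∎

**Corollary 1.** *For EFGs with blocks of constant total size, an alignment within $\varepsilon m$ of optimal can be found in $O((N+m)m^{1-\delta}\log n)$ time.*

**Proof.** An optimal path meets at most $2m$ blocks. Apply Theorem 2 to windows of $4m$ blocks that start $2m$ blocks apart. Repeat $O(\log n)$ times and keep the best alignment. ∎

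This class contains the hard instances of [8].

## 4 Alignment to graphs with cycles

Cycles cause two problems. A walk can remain in a small subgraph and avoid all portals. There is also no topological order with which to limit the search from a portal. We handle these problems in turn.

### 4.1 Parameters and slow intervals

Fix the constants
$$c=\lceil8/\delta(\varepsilon,6)\rceil,\qquad y=\lceil2/\delta(\varepsilon,3c)\rceil,\qquad r=cy,\qquad\kappa=\lceil r/\varepsilon\rceil.$$
The algorithm has a parameter $Z$, which is a power of $\kappa$. Let $D_0$ be the largest power of $\kappa$ not exceeding $m$, and put
$$\hat Z=Z^{4r},\qquad Y=Z^{2y},\qquad D_i=D_0/Z^i,\qquad\sigma=D_y,\qquad\tau=D_r.$$

We try $\lceil1/\varepsilon\rceil$ values $Z_1,Z_2,\dots$, where $Z_{i+1}=Z_i^{4r}$, and return the smallest estimate. Choose $Z_1=n^{\Theta(1)}$ small enough that all $Z^{O(1)}$ terms below are at most $n^{1/10}$ in every trial.

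We may assume $N,m\ge n/Z_1$, since otherwise dynamic programming is fast enough. Delete $o(m)$ final characters so that every value of $\sigma$ divides $m$.

An interval is *aligned* if it has the form $[a\kappa^e,(a+1)\kappa^e]$. Aligned intervals of lengths $\sigma$, $\tau$ and 1 are called *zones*, *pieces* and *positions*.

**Definition 1.** An aligned interval $I$ is *$z$-slow* if the nodes of $W(I)$ lie in a strongly connected subgraph with at most $|I|/z$ nodes. A position is $z$-slow if it lies in a $z$-slow interval.

The sets of $Z_i$-slow positions are nested. Hence, in some trial, at most $\varepsilon m$ positions are $Z$-slow but not $\hat Z$-slow. Call this trial *good*.

**Lemma 2.** *If $W(J)$ has at most $k$ distinct nodes, then all but $O(\kappa Zk)$ positions of $J$ are $Z$-slow.*

**Proof.** The walk visits the strongly connected components of its own subgraph one after another. For a component with $a$ nodes, the indices $j\in J$ with $p_j$ in that component form an interval. Tile it with aligned intervals whose length is the least power of $\kappa$ that is at least $Za$. These are $Z$-slow and miss at most $2\kappa Za$ positions. One more position is lost between consecutive components. ∎

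### 4.2 A skeleton for slow intervals

The *skeleton* $\mathcal K$ has the nodes $(v,j)$ with $\hat Z\mid j$. Its *plain edges* are $(u,j)\to(v,j)$ of cost 1 for $(u,v)\in E$, and $(v,j)\to(v,j+\hat Z)$ of cost $\hat Z$. By (1), replacing the optimal alignment on $I$ by plain edges adds at most $2|I|$.

For each power $t$ of $\kappa$ in $[\hat Z,m]$, take $\Theta(\log n)$ independent decompositions from Lemma 1, with $D=\Theta(t\log^2n/\hat Z)$. For each cluster $X$, fix a center $x$. For each aligned interval $[j,j+t]$, do the following.

1. Cut its substring into $\sqrt{\hat Z}$ equal chunks. Let $F$ be the sum of their distances to $G[X]$.
2. Sample $O(\log n)$ chunks to obtain $\hat F$ with $|\hat F-F|\le\varepsilon t$. Hoeffding's inequality applies because a chunk's distance is at most its length.
3. Add a *stay edge* $(x,j)\to(x,j+t)$ of cost $\hat F+2\varepsilon t$.

The construction takes $\tilde O(Nm/\sqrt{\hat Z})$ time, and $\mathcal K$ has size $\tilde O(Nm/\hat Z)$.

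**Lemma 3.** *With high probability, every skeleton edge can be realized by an alignment of no greater cost. Moreover, for every $\hat Z$-slow interval $I=[j,j']$, the skeleton distance from $(p_j,j)$ to $(p_{j'},j')$ is at most $\mathrm{cost}(I)+4\varepsilon|I|$.*

**Proof.** Joining the optimal chunk walks to each other and to $x$ costs at most $(\sqrt{\hat Z}+1)D\le\varepsilon t$. This gives the first claim.

For the second, put $t=|I|$. The subgraph witnessing slowness has a strongly connected spanning subgraph with at most $2t/\hat Z$ edges. Each decomposition preserves these edges with probability at least $1/2$. Thus some cluster contains $W(I)$, and for that cluster $F\le\mathrm{cost}(I)$. Going to its center, taking the stay edge and going to $p_{j'}$ costs at most $F+3\varepsilon t+2D$. ∎

### 4.3 An order and local searches

Start with $V$ as a level-0 cluster, declared *small*. Its size is at most $YD_0$. For $i=1,\dots,r$, apply Lemma 1 with parameter $D_i$ to the edges inside the small level-$(i-1)$ clusters. Order the resulting clusters topologically inside their parents.

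A level-$i$ cluster is *big* if its size is at least $YD_i$, and small otherwise. Big clusters and level-$r$ clusters are *terminal*. If a big level-$i$ cluster exists, then $\kappa D_i\le\kappa N/Y\le\sigma$.

Let $\mathrm{pos}(v)$ be the total size of the terminal clusters preceding that of $v$. Only removed edges decrease $\mathrm{pos}$. An edge is removed at level $i$ with probability $O(\log^2n/D_i)$, and it then decreases $\mathrm{pos}$ by at most $YD_{i-1}$. By Markov's inequality, with probability $1-o(1)$ the total variation of $\mathrm{pos}$ along the optimal walk is at most $mYZ\log^3n$.

Call $I$ *wild* if the variation along $W(I)$ exceeds $|I|YZ\log^4n$. The wild aligned intervals of any one length cover at most $m/\log n$ positions.

We use $r+1$ types of portals, each with a duration $t_i$.

- For $i\le r$, choose one portal in each big level-$i$ cluster, and set $t_i=\kappa D_i$.
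- For $i=r+1$, choose each node independently with probability $Z^2/\tau$, and set $t_i=\tau$.

The *window* of a type-$i$ portal $x$ consists of the terminal clusters of size at most $YZt_i$ whose $\mathrm{pos}$ is within $YZt_i\log^4n$ of $\mathrm{pos}(x)$. It has size $\tilde O(YZt_i)$.

An *anchor* consists of a type-$i$ portal $x$ and an index $j$ divisible by $t_i/\kappa$ but not by $t_i$. We place it at the skeleton node $(x,j)$. Let $e$ be the next multiple of $t_i$. A *run* from this anchor pays $d(x,v)$ to start at any window node $v$, and then aligns $Q[j+1..e]$ inside the window. Given $d(x,\cdot)$, the cheapest runs to all end nodes can be computed in $\tilde O(YZt_i^2)$ time.

A *route* is a path from $(s,0)$ to position $m$ made of skeleton edges and runs.

**Lemma 4.** *With probability $1-o(1)$, every route costs at least $\mathrm{ed}(Q,G)$, and the good trial has a route of cost at most $\mathrm{ed}(Q,G)+O(\varepsilon m)$.*

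**Proof.** The lower bound follows from Lemma 3.

For the upper bound, say that a subwalk *hits type $i$* if it meets a big level-$i$ cluster, or, for $i=r+1$, a portal of that type. Process the maximal aligned intervals of $[0,m]$ recursively. Apply the first rule that fits $I$.

1. If $I$ is $\hat Z$-slow, use Lemma 3.
2. If $|I|=t_i$ and $W(I)$ hits type $i$, let $I'$ be the first of its $\kappa$ children whose subwalk does so. Recurse on the earlier children. If $I$ is wild or $I'$ is last, cover the remainder by plain edges. Otherwise use plain edges to reach the corresponding portal at the end of $I'$, and then use a run to the end of $I$.
3. If $|I|=\hat Z$, use plain edges.
4. Otherwise recurse on all children.

Each replacement keeps the endpoints of the optimal alignment.

Consider a run in rule 2. Since the recursion reached $I$, the walk $W(I)$ meets no big cluster of level below $i$. All terminal clusters that it meets therefore have size at most $YZt_i$. As $I$ is not wild, $W(I)$ lies in the window, and the run can follow the optimal alignment.

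The detour through the portal adds at most $2|I'|$ edges to $W(I')$, so the extra cost is at most $4|I'|$. Over all types this totals at most $4(r+1)m/\kappa\le8\varepsilon m$. The same bound covers the case where $I'$ is last. Wild intervals add $o(m)$, and rule 1 adds at most $4\varepsilon m$.

It remains to count the positions handled by rule 3. None is $\hat Z$-slow. Within each piece, they lie in a prefix whose subwalk has no type-$(r+1)$ portal. With high probability, every such subwalk has $O(\tau\log n/Z^2)$ distinct nodes. By Lemma 2, only $o(m)$ of these positions fail to be $Z$-slow. In the good trial there are at most $\varepsilon m$ others. ∎

### 4.4 Estimating the cheapest route

**Proof of Theorem 1.** Add a final anchor, reachable at no cost from every $(v,m)$. Assign each other anchor to the piece and zone containing $[j,j+1]$. With high probability there are $O(Z^{2r+3})\le Z^{3r}$ anchors.

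Let $k(a,a')$ be the skeleton distance. For an anchor $a'$ in a later piece than $a$, or the final anchor, define $\mathrm{link}(a,a')$ as the smaller of:

- $k(a,a')$;
- the least cost of a run from $a$ followed by a skeleton path to $a'$.

A run ends at a piece boundary and stays within its zone. The cheapest route is thus an initial skeleton path followed by a chain of links. By (1), replacing a run of duration $t$ by plain edges adds at most $2t$.

*The outer instance.* Take one layer per zone. A vertex records the next anchor of the route. Anchors beyond the current zone pass through at cost zero. An anchor $a$ in the zone has an edge to each reachable anchor $a'$ beyond it, whose cost is that of the cheapest chain through anchors of the zone. This cost lies in $[k(a,a')-2\sigma,\ k(a,a')]$. Add the initial skeleton distances to the first layer.

*The inner instances.* The cost of each such edge is itself a layered optimum, defined in the same way with one layer per piece and with links as edges. To read a zone, compute all its links of types at most $r$. Its links of type $r+1$ are known within $2\tau$. Apply Theorem 3 to all pairs $(a,a')$ with a common set $R$, and clip the estimates to the intervals above. Each estimate has error at most $2\varepsilon\sigma$.

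Apply Theorem 3, with independent randomness, to the outer instance with these estimated costs. The total error is at most $4\varepsilon m$.

*Running time.* The type-$i$ runs in one zone, for $i\le r$, take time
$$\tilde O\!\left(\frac N{YD_i}\cdot\frac\sigma{D_i}\cdot YZD_i^2\right)=\tilde O(N\sigma Z).$$

The type-$(r+1)$ runs take $\tilde O(N\tau YZ^3)$ time per piece. An inner instance has $Z^{r-y}\ge Z^{r/2}$ layers, so $C=6$ applies. The fraction of pieces read is at most $Z^{-4y}\le1/(YZ^3)$. Reading a zone therefore takes $\tilde O(N\sigma Z)$ time.

The outer instance has at least $Z^y$ layers, so $C=3c$ applies. It reads at most a $Z^{-2}$ fraction of the zones, for a total of $\tilde O(Nm/Z)$ time.

Each anchor also needs one search in $G$ and two in $\mathcal K$. These searches take $\tilde O(Z^{3r}Nm/\hat Z)$ time in all. The whole algorithm thus runs in $\tilde O(n^2/Z_1)$ time. Lemma 4 gives correctness, and a median of independent repetitions gives high probability. ∎

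**Corollary 2.** *The edit distance from a string to the nonempty language of a regular expression, or of a nondeterministic automaton without empty transitions, can be estimated within $\varepsilon n$ in $O(n^{2-\delta})$ time. Here $n$ is the total input size.*

**Proof.** A regular expression converts to such an automaton in $O(n\log^2n)$ time and size [13]. The distance is at most $n$, by comparison with a shortest word of the language.

Take new letters $\mathtt a$ and $\mathtt b$. Attach a path spelling $\mathtt a^{2n}$ before the initial state, and a shared path spelling $\mathtt b^{2n}$ after the accepting states. Use the query $\mathtt a^{2n}Q\mathtt b^{2n}$.

A walk missing either new letter costs at least $2n$. Every other walk spells a word of the language between the new letters, and erasing those letters cannot increase edit distance. The optimum is therefore the required distance, and Theorem 1 applies. ∎

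## 5 Sampling a layered graph

We now prove Theorem 3. The notation of this section is independent of Sections 3 and 4. Fix a large perfect square $q$, and put
$$T_0=q^2,\qquad M_0=q^{200},\qquad\lambda=T_0^{-2},\qquad\beta=4/\sqrt q.$$

### 5.1 Graded instances

A *graded instance* is a layered graph with weights $w^0,\dots,w^T$ such that $0\le w^k-w^{k-1}\le1$ on every edge. Each $U_t$ carries a *prior* $\mu_t$, a nonnegative measure of total mass at most one. The *price* of $x\in U_t$ is
$$\mathrm{pr}(x)=\min\{T^2,\ \log(1/\mu_t(x))\}.$$

**Definition 2.** An *$(M,T,a,\theta,b)$-estimator* acts on graded instances of length $M$. It first draws a seed, independently of the instance, which determines *depths* $X_t\in\{0,\dots,T\}$. It sees the graph, the priors, and grades $0,\dots,X_t$ of each layer $t$. It may toss further coins, and it outputs a number $Y$. We require:

1. For every layer, $\mathbb E\,e^{-\lambda(T-X_t)}\le e^{-\lambda a}$.
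2. There are fixed $b_0,\dots,b_M\ge0$, of sum at most $bM$, such that for every instance and path $P$, with probability at least $1-\exp(-T^{40})$,
$$w^T(P)-\theta M-\sum_tb_t\,\mathrm{pr}(P_t)\ \le\ Y\ \le\ \mathrm{opt}(w^T). \tag{2}$$

Thus $a$ measures the number of unread grades and $\theta$ measures the error. Ignoring a fixed number of grades gives $a=\theta$. We seek $a>\theta$. Instances with increments at most $\Delta$ are handled by scaling.

### 5.2 An estimator of constant size

**Lemma 5.** *There is an $(M_0,T_0,a,\theta,\beta)$-estimator with $a=\frac{T_0+1}2-0.25$ and $\theta=\frac{T_0+1}2-0.6$.*

**Proof.** Write $M=M_0$ and $T=T_0$. Split the layers into $g=M/q$ groups of $q$. Independently for each group, choose $k$ uniformly from $\{1,\dots,T\}$ and sample each layer with probability $1/10$. Sampled layers have depth $k$, and the others have depth $k-1$.

Then $\mathbb E(T-X_t)=(T+1)/2-0.1$. Hoeffding's lemma gives condition 1, since $\lambda^2T^2/8=\lambda/8$.

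*The estimate for a group.* Fix connected endpoints $u,v$. Let $F^j$ be the maximum grade-$j$ weight between them. For a $u$–$v$ path $\pi$, put
$$\gamma^j(\pi)=(w^j(\pi)-F^{j-1})_+/q\in[0,1].$$

Call a vertex *cheap* if its prior is at least $2^{-\sqrt q}$. If either endpoint is not cheap, set $Z(u,v)=F^{k-1}$.

Otherwise, draw $\pi$ from the distribution $p^k$ proportional to
$$\prod_{t\text{ interior}}\mu_t(\pi_t)\ \prod_{j<k}(1+\gamma^j(\pi)).$$
If all these products vanish, take any fixed path. Estimate $w^k(\pi)-w^{k-1}(\pi)$ by ten times its sampled part, and call this estimate $S$. Define $Z(u,v)$ by clipping $w^{k-1}(\pi)+S-q/100$ to $[F^{k-1},F^{k-1}+q]$.

The path is independent of the sample. Hence $S$ has error at most $q/100$, except with probability $e^{-\Omega(q)}$. When it is accurate,
$$F^{k-1}+q\gamma^k(\pi)-q/50\ \le\ Z(u,v)\ \le\ F^k.$$

Output the maximum of $\sum Z$ over sequences of group endpoints, minus $M/100$.

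*Upper bound.* An inaccurate group overestimates by at most $q$, and only groups with cheap endpoints can do so. After identifying all non-cheap vertices, there are at most $(2^{\sqrt q}+1)^{g+1}$ endpoint sequences. For each, the probability of more than $g/100$ inaccurate groups is at most $2^ge^{-\Omega(qg)}$. The upper bound in (2) therefore fails with probability at most $e^{-g}$.

*Lower bound.* Restrict $P$ to one group, and let $c$ be the sum of its interior prices. We claim that
$$\sum_{k=1}^T\mathbb E_{\pi\sim p^k}\gamma^k(\pi)\ \ge\ \ln2\sum_{k=1}^T\gamma^k(P)-c. \tag{3}$$
This is trivial if some price is capped at $T^2$. Otherwise, the total unnormalized path mass starts at most at one and is multiplied by $1+\mathbb E\gamma^k$ in round $k$. The final mass of $P$ is at least $2^{-c+\sum_k\gamma^k(P)}$. Taking logarithms proves (3).

Moreover,
$$F^{k-1}+q\ln2\cdot\gamma^k(P)\ \ge\ (1-\ln2)\,w^{k-1}(P)+\ln2\cdot w^k(P)\ \ge\ w^T(P)-q(T-k+1-\ln2).$$
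Averaging over $k$, and using $\ln2>0.69$, gives for the endpoints $u,v$ of $P$
$$\mathbb EZ(u,v)\ \ge\ w^T(P)-q\Big(\frac{T+1}2-0.65\Big)-\frac cq-\sqrt q\,\big(\mathrm{pr}(u)+\mathrm{pr}(v)\big).$$
This also holds if an endpoint is not cheap, because the last term then exceeds $q$ in magnitude.

Over all groups, the price coefficients sum to at most $\beta M$. The group estimates along $P$ are independent and have ranges of length $qT$. Their sum falls more than $M/100$ below its mean with probability $e^{-\Omega(g/T^2)}$. This proves (2). ∎

The prices in (2) can be of order $\log L$, much larger than the gain $a-\theta$. The next construction lets us pay this amount once, rather than at every scale.

### 5.3 Blocks and local priors

Consider a layered graph of length $L$, with known weights $w^0$ and priors $\mu_t$. Let $D(x,y)$ be the maximum $w^0$-weight from $x$ to $y$. Take integers $M,K,\Gamma,H$ with
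$$\Gamma\ge4(K+1),\qquad M\ge\Gamma^2,\qquad L\ge M^{K+2}.$$
Put $J=\lfloor\log M/(2\log\Gamma)\rfloor$. Choose $j$ uniformly from $\{1,\dots,J\}$, and set $A_h=\Gamma^{2j}M^h$ and $r_h=A_h/\Gamma$.

A *level-0 block* consists of $A_0$ *active* layers, with a margin of $2r_0$ layers on each side. A *level-$h$ block* consists of $M$ consecutive level-$(h-1)$ blocks, with a margin of $2r_h$ layers on each side. The boundaries $t_0,\dots,t_M$ of its children are its *waypoints*. It has $A_h$ active layers and length $A_h(1+4(h+1)/\Gamma)\le2A_h$.

Tile the integers with level-$K$ blocks, using a uniformly random shift. Keep the blocks contained in $[0,L]$. Two facts follow.

- **(B1)** At most $8(K+1)L/\Gamma$ layers are inactive.
- **(B2)** Given $j$, a fixed index is the $i$-th waypoint of a level-$h$ block with probability at most $1/A_h$. The same holds for each endpoint.

Call $x\in U_t$ *heavy* if $\mu_t(x)\ge2^{-H}$, and *light* otherwise. Independently for each $t$, order the heavy vertices randomly, by sampling without replacement in proportion to $\mu_t$.

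For a block with end vertices $u,v$ and a waypoint $t$, sort the heavy $x\in U_t$ by decreasing $D(u,x)+D(x,v)$, breaking ties in a fixed way. For $0\le i\le H$, let $C_i$ be the longest prefix of mass at most $2^{-i}$. Define the *local prior*
$$\nu_t^{u,v}(x)=\frac1{(H+1)^2}\sum_{i:\,x\in C_i}\frac1{\mathrm{rank}_i(x)},$$
where $\mathrm{rank}_i$ is the rank within $C_i$ in the random order. Its mass is at most one, since $|C_i|\le2^H$.

**Lemma 6.** *For every path $P$ there is a random path $P'$ with the following properties.*

1. *It agrees with $P$ on the active layers, and $w^0(P')\ge w^0(P)$.*
2. *At every block endpoint $t$, the vertex $P'_t$ is heavy if $P_t$ is.*
3. *For any $b_0,\dots,b_M\ge0$ of sum at most $bM$,*
$$\mathbb E\sum_{h=1}^K\ \sum_{\text{level-}h\text{ blocks}}A_{h-1}\!\!\sum_{i:\,P_{t_i}\text{ heavy}}\!\!b_i\log\frac1{\nu(P'_{t_i})}\ \le\ b\!\!\sum_{t:\,P_t\text{ heavy}}\!\!\left[\Big(1+\frac1J\Big)\log\frac1{\mu_t(P_t)}+K\big(1+2\log(H+1)\big)\right].$$

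*Here $\nu$ is the local prior for the end vertices of $P'$ in that block.*

**Proof.** For heavy $P_t$, let $S_t(r)$ be the set of heavy vertices of $U_t$ that lie on a path with two properties: it agrees with $P$ outside $(t-r,t+r)$, and its $w^0$-weight is at least $w^0(P)$. These sets contain $P_t$ and grow with $r$. Hence
$$\varphi_t(r)=\log\mu_t(S_t(r))$$
is nondecreasing, with total increase at most $\log(1/\mu_t(P_t))$.

At each waypoint $t$ of a level-$h$ block with $P_t$ heavy, reroute $P$ through the first vertex of $S_t(r_{h-1})$ in the random order. The rerouting intervals are disjoint and lie in margins. The resulting path $P'$ satisfies properties 1 and 2.

Fix such a waypoint, in a block $[s,s']$. Condition on the blocks and on the orders at all other indices. This fixes $u=P'_s$ and $v=P'_{s'}$. Let $P^\circ$ be $P$ with only the detours at $s$ and $s'$, if any. Define
$$B=\{x\in U_t\text{ heavy}:\ D(u,x)+D(x,v)\ge w^0(P^\circ[s,s'])\}.$$
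Then
$$S_t(r_{h-1})\subseteq B\subseteq S_t(\Gamma A_h).$$
The first inclusion holds because $P^\circ$ agrees with $P$ on $[t-r_{h-1},t+r_{h-1}]$. For the second, replace $P^\circ[s,s']$ by the best path through $x$. This loses no weight and changes $P$ only within distance $3A_h$ of $t$.

The set $B$ is a prefix of the sorted list. Thus some $C_i$ contains $B$ and has mass at most $2\mu_t(B)$. Write $S=S_t(r_{h-1})$. A vertex $x\notin S$ precedes all of $S$ with probability at most $\mu_t(x)/\mu_t(S)$. The expected rank of $P'_t$ in $C_i$ is therefore at most $\mu_t(C_i)/\mu_t(S)$. By Jensen's inequality,
$$\mathbb E\log\frac1{\nu(P'_t)}\le\varphi_t(\Gamma A_h)-\varphi_t(A_{h-1}/\Gamma)+1+2\log(H+1).$$

By (B2), each pair $(t,h)$ contributes this bound with coefficient at most $b$. Summing the differences over $h$ gives
$$\varphi_t(\Gamma A_K)-\varphi_t(A_0/\Gamma)+\sum_{h=1}^{K-1}\big[\varphi_t(\Gamma A_h)-\varphi_t(A_h/\Gamma)\big].$$
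The first difference is at most $\log(1/\mu_t(P_t))$. The intervals $(\Gamma^{2j-1}M^h,\Gamma^{2j+1}M^h)$ are disjoint over all $j$ and $h$. Averaging over $j$ bounds the remaining sum by $J^{-1}\log(1/\mu_t(P_t))$. ∎

We use this construction twice, with the following terminology. A weighting is *masked* by replacing it with $w^0$ on inactive layers. A *table* for a block assigns a value to each connected pair of end vertices.

Given tables for the children of a block, its *subinstance* for $(u,v)$ has one layer per child, with the table entries as weights. We add $D(u,\cdot)$ to the first layer and $D(\cdot,v)$ to the last, omit edges of weight $-\infty$, and use the local priors. To *assemble* the level-$K$ tables is to compute the best full path using these tables, with $w^0$ outside the blocks.

### 5.4 Composing estimators

**Lemma 7.** *Suppose an $(M,T,a,\theta,b)$-estimator satisfies*
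$$T\ge T_0,\qquad T^{100}\le M\le2^T,\qquad0\le\theta\le a\le T,\qquad\beta\le b\le1.$$
*For every integer $K\in[T^3,T^{16}]$, there is an estimator with*
$$M'=M^{K+2},\qquad T'=KT,\qquad a'=Ka-O(\lambda^{-1}\log T),$$
$$K\theta\le\theta'\le K\theta+O(1+bK\log T),\qquad b'=b(1+1/J)(1+1/T')^2.$$
*Here $J\ge1$, $J=\Omega(\log M/\log T)$, and all hidden constants are absolute.*

**Proof.** Build the blocks with $L=M'$, $\Gamma=8(K+1)T'\le T^{34}$ and $H=T'^2$. Give each block of positive level an independent seed for the given estimator.

*Tables.* Define tables $\Phi^k$ for all integers $k\le T'$. For $k\le0$, put $\Phi^k=D$. For $k>0$, a level-0 table is the exact optimum under the masked $w^k$.

For a level-$h$ block and a pair $(u,v)$, use the children's tables $\Phi^{k-T},\dots,\Phi^k$ as the grades of the subinstance. If both $u$ and $v$ are heavy, apply the estimator with the block's seed and scale $A_{h-1}$. Otherwise, compute the exact optimum of the lowest grade. Obtain $\Phi^k(u,v)$ by clipping the result to
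$$[\Phi^{k-1}(u,v),\ \Phi^{k-1}(u,v)+A_h].$$
Clipping ensures that the parent receives a valid graded instance. Output the assembled tables $\Phi^{T'}$.

*Depths.* Computing a block up to grade $k$ requires child $i$ only up to grade $k-T+X_i$. The depth of an active layer is therefore a sum of $K$ independent depths. Inactive layers have depth zero. Condition 1 holds with parameter $Ka$.

*Accuracy.* Fix $P$ and take $P'$ from Lemma 6. A block's seed is independent of its subinstances and of $P'$. There are at most $LT'2^{2H}=\exp(O(T^{34}))$ calls. Except with probability $\exp(-T^{39})$, all their upper bounds hold, as do their lower bounds along $P'$.

On this event, induction shows that no table exceeds the optimum under the masked $w^{T'}$.

Charge a level-$h$ block
$$A_h\theta+A_{h-1}\sum_ib_i\,\mathrm{pr}(P'_{t_i}),$$
using the prices of its subinstance. Charge a further $A_hT$ if $P'$ has a light endpoint in it. Let $W$ be the masked $w^{T'}$-weight of $P'$ in the block. Let $\Lambda$ be the total charge of the block and its descendants. At the endpoints of $P'$, we claim that
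$$\Phi^k\ \ge\ W-(T'-k)A_h-\Lambda. \tag{4}$$

This is immediate for $h=0$ or $k\le0$. Otherwise, the unclipped value satisfies (4) by induction on $h$ and by (2). At a light endpoint, the further charge pays for using the lowest grade. The upper clipping limit also satisfies (4), by induction on $k$. This proves the claim.

By (B1), masking loses at most $L$. The $\theta$-charges total at most $K\theta L$. Lemma 6 bounds the expected price charges at indices where $P_t$ is heavy. By (B2), an index where $P_t$ is light contributes in expectation at most
$$K(bT^2+2T)\le bT'^2,$$
which is $b$ times its price in the new instance.

The output is thus at least $w^{T'}(P)$ minus a nonnegative random loss, whose mean is at most
$$L\big(K\theta+O(1+bK\log T)\big)+b(1+1/J)\sum_t\mathrm{pr}(P_t).$$

*Amplification.* By Markov's inequality, the loss is at most $1+1/T'$ times this bound with probability at least $1/(T'+1)$. The maximum of $3(T'+1)$ independent copies therefore satisfies both sides of (2) with probability at least $0.9$. The median of $O(T'^{40})$ such maxima has the required confidence.

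The new depth is the maximum over $T^{O(1)}$ copies. This multiplies the exponential moment by at most $T^{O(1)}$, giving $a'$. The second factor $1+1/T'$ in $b'$ accounts for the $L+1$ vertex sets. ∎

**Lemma 8.** *For every sufficiently large $x$, there is an estimator with $\sqrt x\le M\le x$ and*
$$a-\theta\ge\frac T{4T_0},\qquad\theta\ge\frac T3,\qquad b\le3\beta,\qquad\frac{\log M_0}{T_0}\le\frac{\log M}T\le\frac{2\log M_0}{T_0}.$$
*Its running time is polynomial in $M$ and the width, with degree $O(q)$.*

**Proof.** Start from Lemma 5 and repeatedly apply Lemma 7 with $K=T^3$. This gives parameters $(M_i,T_i)$ with $T_{i+1}=T_i^4$.

Take the largest $i$ with $M_{i+1}\le x$. Apply a last step to estimator $i$, with $K=\lfloor\log x/\log M_i\rfloor-2$. Then
$$T_i^3\le K\le(T_i^3+2)(T_i^{12}+2)\le T_i^{16},$$
and the resulting length lies in $[\sqrt x,x]$.

One step decreases $(a-\theta)/T$ by
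$$O\!\left(\frac{\log T}{\lambda T^4}+\frac{\beta\log T}T\right).$$
These losses sum to $o(1/T_0)$ as $q$ grows, while the initial ratio is $0.35/T_0$. The ratio $\theta/T$ never decreases. The ratio $\log M/T$ is multiplied by $1+2/K$ at each step.

The first step multiplies $b$ by at most $2+o(1)$. At later steps $\log M\ge T/T_0\ge T^{3/4}$, so the factors are $1+O(T^{-1/2})$. This proves the stated bounds and maintains the hypotheses of Lemma 7.

For the running time, let $W$ be the width. The base estimator enumerates at most $W^{q+1}$ paths per group. A composition does polynomial work and makes $M'^{O(1)}\min(W,2^{T'^2})^2$ calls. Use the bound $W$ at the outermost step and the other bound inside it. Over the inner steps, both $\sum_i\log M_i$ and $\sum_iT_i^2$ are $O(\log M)$. The product of the call counts is therefore polynomial. All numbers are rationals of polynomial length. ∎

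### 5.5 From a small gain to a small error

**Proof of Theorem 3.** Put $K=\lceil16T_0\ln(1/\varepsilon)\rceil$. Take the estimator of Lemma 8 with $x=L^{1/(K+2)}$. Then $T=\Theta(\log L)$ for fixed $q$ and $\varepsilon$, and, with an absolute constant,
$$\log L=O\big(T\log(1/\varepsilon)\log q\big). \tag{5}$$

Let
$$\alpha=a-\theta,\qquad k_0=\lceil T-a+\alpha/2\rceil,\qquad z=T-k_0,\qquad\rho=\theta/z.$$
For large $L$ we have $\theta+\alpha/4\le z\le T$. Hence $\rho\le1-1/(16T_0)$ and $\rho^K\le\varepsilon$. Condition 1 and Markov's inequality give
$$\Pr[X_i>k_0]\le e^{-\lambda\alpha/2}. \tag{6}$$

Build the blocks with uniform priors, $\Gamma=\lceil8(K+1)/\varepsilon\rceil$ and $H=\lceil C\log L\rceil$. Every vertex is heavy. Let $\Psi$ denote the exact table of a block under the masked $w$.

*Tables.* Set $\Phi=D$ at level 0. At level $h$, put $\Delta_h=A_{h-1}\rho^{h-1}/z$. Give each child the grade-$k$ table
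$$\Phi+\min\big\{(\Psi-\Phi)_+,\ (k-k_0)_+\Delta_h\big\}.$$
Apply the estimator to each subinstance, with scale $\Delta_h$ and one independent seed per block. Its outputs form the block's table $\Phi$. Finally, assemble the level-$K$ tables.

*Layers read.* A child's exact table is needed only when its depth exceeds $k_0$. In that case we read all its layers. By (5) and (6), a fixed layer is read with probability at most
$$Ke^{-\lambda\alpha/2}\le L^{-2\delta},$$
where $\delta=1/\mathrm{poly}(q,\log(1/\varepsilon))$. The set of layers read depends only on the blocks and seeds.

*Accuracy.* Apply Lemma 6 to an optimal path $P$. There are polynomially many calls, so all the required instances of (2) hold except with probability $L^{-\omega(1)}$. On this event, $\Phi\le\Psi$ by induction.

Charge each level-$h$ block $\Delta_h\sum_ib_i\,\mathrm{pr}(P'_{t_i})$. Let $W$ be the masked weight of $P'$ in a block, and let $\Lambda$ be the total charge within it. We claim that, along $P'$,
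$$\Phi\ge W-A_h\rho^h-\Lambda.$$

This holds at level 0. Suppose it holds for a child. Since $z\Delta_h=A_{h-1}\rho^{h-1}$, the child's top-grade entry is at least its own $W-\Lambda$. The estimator then loses $\theta M\Delta_h=A_h\rho^h$, plus the new charge. This proves the claim.

We have $\Delta_h\le3A_{h-1}/T$. By Lemma 6 and (5), the expected total charge is
$$O\!\left(\frac{\beta L}T\,(C\log L+K\log H)\right)=L\left(O\!\left(\frac{C\log(1/\varepsilon)\log q}{\sqrt q}\right)+o(1)\right).$$
Choose $q=\mathrm{poly}(C/\varepsilon)$ so that this is at most $\varepsilon L/4$. With probability at least $3/4$, the total charge is at most $\varepsilon L$. Masking and the terms $A_K\rho^K$ each lose at most another $\varepsilon L$.

Take $\lceil\log^2L\rceil$ independent repetitions. Discard any that would read more than $10L^{1-2\delta}$ layers, and return the largest remaining output. Together they read at most $L^{1-\delta}$ layers. Each repetition is kept and has error at most $3\varepsilon L$ with probability at least $1/2$. Except with probability $L^{-\omega(1)}$, some repetition does so and none overestimates. Rescaling $\varepsilon$ completes the proof. ∎

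**Corollary 3.** *Given a nondeterministic oblivious read-once branching program of polynomial width, the Hamming distance of a length-$m$ input to its nonempty language can be estimated within $\varepsilon m$ using $m^{1-\Omega(1)}$ nonadaptive queries.*

**Proof.** Keep only the edges on accepting paths. Give an edge weight one if it is consistent with its input symbol, and zero otherwise. Apply Theorem 3 with $w^0=0$. ∎

Newman [17] proved constant-query testability for constant width. Bollig [3] showed that this does not extend to programs of almost linear size. Corollary 3 shows that a polynomial saving persists at every polynomial width, even for distance estimation.

## 6 Discussion

The quadratic barrier for labeled graphs, including the EFG instances of [8], does not survive an additive error of $\varepsilon|Q|$. The result is asymptotic: the constants are large and $\delta$ is very small.

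Our bound is stated in terms of $n=N+m$. It improves on $O(Nm)$ when $N$ and $m$ are within a small polynomial factor of each other, as in the reduction of [8]. For short queries against much larger graphs, we obtain a saving only under a structural assumption, as in Corollary 1. It remains open whether $O(Nm^{1-\delta}+m)$ time is possible for all graphs. We also leave open recovering the alignment in graphs with cycles, and reducing the error to $m^{1-\Omega(1)}$.
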